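\documentclass[letterpaper,11pt]{article}
\usepackage{amssymb,amsmath,amsthm,fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\pE}{\widetilde{\mathbb{E}}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title{Detecting Low Log-Densities -- Coloring $3$-Colorable Graphs\\
with $n^{\eps}$ Colors in Time $2^{n^{\eps}}$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Suppose that an $n$-vertex graph has a clique, or an independent set, on a
constant fraction of its vertices. The known efficient algorithms for
finding one lose a fixed power of $n$, and so do the algorithms for coloring
$3$-colorable graphs. To our knowledge, coloring such a graph with
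$n^{\eps}$ colors has so far required time $\exp(n^{1-O(\eps)})$.

For all constants $\alpha,\eps>0$, we give a deterministic algorithm that
runs in time $2^{O(n^{\eps})}$ and finds a clique of size
$\Omega(n^{1-\eps})$ in any graph with a clique of size $\alpha n$. For every
constant $q$, it follows that $q$-colorable graphs can be colored with
$O(n^{\eps})$ colors in time $2^{O(n^{\eps})}$. Hence neither problem is
NP-hard to approximate within any polynomial factor, unless NP has
subexponential time algorithms. We also obtain a counterpart to the
log-density principle for Densest $k$-Subgraph: if some induced subgraph of
linear size has average degree $d$, then we find one on $\Omega(n^{1-\eps})$
vertices with average degree at most $d$, however dense the host graph is.

The main new ingredient is a gluing theorem. If a random partition keeps each
edge inside a part with constant probability, and every part is
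$\chi$-colorable, then the whole graph can be colored with
$n^{\eps}\chi^{O(1)}$ colors. This lets us apply spectral decompositions,
which discard most of the edges, to problems in which every edge matters.
\end{abstract}

\section{Introduction}

There are two natural ways to relax the search for a $k$-clique. One may keep
the size and give up on density, which leads to the Densest $k$-Subgraph (DkS)
problem. One may also keep the density and give up on size. This paper is
about the second relaxation, when $k$ is a constant fraction of $n$. In the
complement graph this is the problem of finding a large independent set in a
graph that has one of linear size, which is the basic step in coloring
$q$-colorable graphs.

For both relaxations the known approximation ratios are powers of $n$, and the
central question is whether such a loss is necessary. For DkS, Bhaskara,
Charikar, Chlamtac, Feige and Vijayaraghavan~\cite{BCCFV} achieve a ratio of
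$n^{1/4+\eps}$ by detecting subgraphs whose \emph{log-density} (the logarithm
of the average degree, to the base of the number of vertices) exceeds that of
the host graph. They also show that time $2^{n^{O(\eps)}}$ improves the ratio
to $n^{1/4-\eps}$. There is evidence that mildly exponential time cannot buy
much more: for every $\eps>0$, a gap of $n^{1/4-\eps}$ survives
$n^{\delta}$ levels of the Lasserre hierarchy for some
$\delta>0$~\cite{JPRX}. See~\cite{Man} for conditional hardness results.

Coloring $3$-colorable graphs has looked much the same. Wigderson's
algorithm~\cite{Wig} uses $O(\sqrt n)$ colors. A long sequence of
combinatorial and semidefinite programming (SDP) algorithms,
including~\cite{Blum,KMS,ACC,Chl,KTY}, has brought the exponent below $1/5$,
but every polynomial time bound that we know of is a fixed power of $n$. The
same holds for finding independent sets in graphs that have one of size
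$\alpha n$, for constant $\alpha<1/2$~\cite{AK}. The basic SDP relaxation has
a polynomial integrality gap~\cite{FLS}. With more time, Guruswami and
Jain~\cite{GJ} color $3$-colorable graphs with $O(n^{\eps})$ colors in time
$\exp(\tilde O(n^{1-3\eps}))$. The lower bounds are far from polynomial.
Hardness for every constant number of colors follows from hardness of
$d$-to-$1$ games with perfect completeness~\cite{DMR,GSa}; see~\cite{FMW} for
recent work on these games.The closest approach to ours combines SDP hierarchies with spectral information. Arora
and Ge~\cite{AG} used it to color graphs with few large eigenvalues, and Bafna,
Hsieh and Kothari~\cite{BHK} to find independent sets in expanders. For Unique
Games, Arora, Barak and Steurer~\cite{ABS} reduce arbitrary graphs to graphs
with $n^{\eps}$ large eigenvalues by deleting some edges, and obtain a
subexponential algorithm. For coloring this reduction does not suffice, since
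the deleted edges must be properly colored too.

\subsection{Our results}

We show that for cliques of linear size, and for coloring, mildly exponential
time removes the polynomial loss altogether.

\begin{theorem}\label{thm:main}
For all constants $\alpha,\eps\in(0,1)$ there is a deterministic algorithm
that runs in time $2^{O(n^{\eps})}$ and, given an $n$-vertex graph with an
independent set of size $\alpha n$, finds an independent set of size
$\Omega(n^{1-\eps})$. The same holds for cliques.
\end{theorem}

\begin{theorem}\label{thm:color}
For all constants $q\ge 3$ and $\eps\in(0,1)$ there is a deterministic
algorithm that colors every $q$-colorable graph with $O(n^{\eps})$ colors in
time $2^{O(n^{\eps})}$.
\end{theorem}

Note that the two exponents tend to zero \emph{together}. Thus any fixed
polynomial ratio can be achieved in time $2^{O(n^{\delta})}$ for every
$\delta>0$. Let $\mathrm{SUBEXP}=\bigcap_{\delta>0}\mathrm{DTIME}(2^{n^\delta})$.

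\begin{corollary}\label{cor:nohard}
Suppose $\mathrm{NP}\not\subseteq\mathrm{SUBEXP}$. Then for all constants
$q,\alpha,\eps>0$, neither of the following is NP-hard under polynomial time
reductions: distinguishing chromatic number at most $q$ from at least
$n^{\eps}$, and distinguishing independence number at least $\alpha n$ from at
most $n^{1-\eps}$.
\end{corollary}

The assumption that $\alpha$ is constant cannot be weakened to
$\alpha=n^{-\eps}$, since it is NP-hard to distinguish independence number
$n^{1-\eps}$ from $n^{\eps}$~\cite{Zuc}.

In Section~\ref{sec:ext} we derive three further consequences. The first is a
mirror image of the main theorem of~\cite{BCCFV}: a subgraph of linear size
whose log-density is \emph{lower} than that of the host graph can be matched
by one that we find, on $\Omega(n^{1-\eps})$ vertices. The second is an
analogue of Theorem~\ref{thm:main} for balanced bicliques. The third is that
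PCPs with constant completeness, constantly many free bits and polynomially
small soundness error exist only for languages in SUBEXP.

The main technical contribution is a statement about arbitrary graphs, which
uses the following notion.

\begin{definition}\label{def:cover}
A sequence of $s$ partitions of the vertex set of $G$ is a \emph{$c$-cover} if
for every edge, at least $cs$ of the partitions put both endpoints in the same
part.
\end{definition}

\begin{theorem}\label{thm:glue-informal}{\bf (informal)}
For all $c,\eps>0$ there is a constant $t$ with the following property. If
$G$ has a $c$-cover by $O(\log n)$ partitions, and every part is colored with
$\chi$ colors, then $G$ can be colored efficiently with $n^{\eps}\chi^{t}$
colors.
\end{theorem}

Theorem~\ref{thm:glue} is the precise statement. For comparison, the product
of all the given colorings uses $\chi^{O(\log n)}$ colors, which may exceed
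$n$ even for $\chi=3$.

\paragraph{Outline of techniques.}
We solve $O(n^{\delta})$ levels of the Lasserre hierarchy, and consider the
vertices whose value is at least some constant $p$. The SDP vectors of
adjacent vertices have constant negative correlation. A spectral
decomposition then yields a $c$-cover, for a small constant $c$, in which
every part is \emph{flat}: all of its vectors have a constant projection on
the span of $n^{\delta}$ vectors. By conditioning on the corresponding
$n^{\delta}$ variables, we split a flat part into $O(\log n)$ sets, in each of
which all values have risen by a constant. We color these sets recursively and
glue the colorings. The recursion has constant depth, since vertices of value
above $1/2$ form an independent set.

The decomposition adapts~\cite{ABS} and Steurer's version of it for small
eigenvalues~\cite{Ste}. The conditioning step follows~\cite{BRS,GSi,AG}; it
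plays the role that guessing clusters of $n^{\eps}$ vertices plays
in~\cite[Section~5]{BCCFV}. We prove the versions that we need. The gluing
theorem is new, to our knowledge. Its proof draws on the $\eps$-net argument
of Haussler and Welzl~\cite{HW}, and is related in spirit to the
$\Delta$-system method of F\"uredi~\cite{Fur}.

Our results have two limitations. The constant $t$ comes from a compactness
argument, so we give no useful bound on the dependence on $\eps$. Also, the
running time is not polynomial, and we leave open whether $n^{\eps}$ colors
can be achieved in polynomial or quasi-polynomial time. We do not improve the
approximation ratio for DkS itself.

\subsection{Organization of paper}

Section~\ref{sec:notation} fixes notation. Section~\ref{sec:glue} proves the
gluing theorem, starting from a simple model, and makes no use of SDPs.
Section~\ref{sec:alg} presents the algorithm and proves
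Theorem~\ref{thm:main}. Section~\ref{sec:ext} proves Theorem~\ref{thm:color}
and the other consequences.

\section{Notation and some simplifications}\label{sec:notation}

The input graph $G(V,E)$ has $n$ vertices, and $G[W]$ is the subgraph induced
on $W$. Colorings are always proper. For a nonempty set $F$ of edges with
positive weights, $w(F)$ is its total weight. A \emph{random edge} $(u,v)$ of
$F$ is chosen with probability proportional to its weight and is oriented at
random, and $\pi_F$ is the distribution of $u$. We use the following
conventions.
\begin{enumerate}
\item We work with independent sets. Cliques are handled by complementing $G$.
\item The symbol $n$ keeps its meaning when we recurse on subgraphs.
\item We assume that $n$ exceeds a constant depending on the fixed parameters.
Smaller instances are solved by exhaustive search. Constants in $O(\cdot)$ and
$\Omega(\cdot)$ may depend on these parameters.
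\end{enumerate}

\section{Gluing colorings}\label{sec:glue}

The goal of this section is the following theorem.

\begin{theorem}\label{thm:glue}
For all $c,\eps\in(0,1)$ there is an integer $t=t(c,\eps)\ge1$ such that the
following holds for large $n$. Suppose we are given a graph on at most $n$
vertices, a $c$-cover by $s\le\log^2 n$ partitions, and a coloring of each
part with at most $\chi$ colors. Then in polynomial time we can color the
graph with at most $n^{\eps}\chi^{t}$ colors.
\end{theorem}

\subsection{The product model}

As motivation, let the vertices be all $n$ words of length $s$ over some
alphabet, and let the $i$th partition group them by their $i$th letter. If
$s\le 1/\eps$, the product of the $s$ colorings uses at most $\chi^{1/\eps}$
colors. If $s>1/\eps$, we give each part of the first partition its own
palette, and use $n^{1/s}\chi\le n^{\eps}\chi$ colors.

In the first case we pay for several letters, one of which every edge is sure
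to preserve. In the second case we pay for a single letter, which an edge may
fail to preserve, but which has few possible values. In general the letters
are dependent, and we need a mixture of the two arguments. Each vertex will
pick about $m$ of its letters, so that the letters it shares with any neighbor
narrow down one of the picked letters to $n^{x}$ possible values. This will
cost about $n^{mx}\chi^{m}$ colors. Since a vertex carries only $\log n$ bits,
one expects $x=O(1/m)$ to be achievable for every $m$, but this gives nothing.
We show next that for \emph{some} bounded $m$, one can take $x$ to be an
arbitrarily small multiple of $1/m$.

\subsection{Choosing a scale}

Let $K$ be a finite nonempty set. A \emph{cost function} on $K$ assigns a
number $d(a\mid Q)\ge0$ to every $a\in K$ and every finite sequence $Q$ of
elements of $K$, so that every sequence $a_1,\dots,a_N$ satisfies
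\begin{equation}\label{eq:chain}
\sum_{l=1}^{N} d(a_l\mid a_1,\dots,a_{l-1})\le 1 .
\end{equation}
Sequences may be empty and may have repetitions. It is essential in the next
lemma that $C$ does not depend on $\gamma$.

\begin{lemma}\label{lem:net}
For every $c\in(0,1)$ there is an integer $C=C(c)$, and for every $\gamma>0$
there is an integer $M=M(c,\gamma)$, such that the following holds. For every
$K$ and every cost function on $K$, there are an integer $1\le m\le M$ and a
set $A\subseteq K$ with $|A|\le Cm$ such that: for every $J\subseteq K$ with
$|J|\ge c|K|$, some $a\in A$ and some sequence $Q$ of fewer than $m$ elements
of $J$ satisfy $d(a\mid Q)\le\gamma/m$.
\end{lemma}

Set
\[ \beta=c^2/2,\qquad \theta=\beta/2,\qquad \eta=(\theta/2)^4,\qquad
   C=\lceil \eta^{-1}\ln(1/\theta)\rceil+1 .\]
Let $L_m(Q)=\{a\in K: d(a\mid Q)\le\gamma/m\}$. Call a sequence $P\in K^m$
\emph{predictive} if it has a prefix $Q$, of length less than $m$, with
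$|L_m(Q)|\ge\eta|K|$. The heart of the matter is to find one value of $m$ that
works for all sets $J$.

\begin{claim}\label{clm:scale}
There is $M=M(c,\gamma)$ such that for every $K$ and every cost function, some
$1\le m\le M$ has the following property. For every $J\subseteq K$ with
$|J|\ge c|K|$, a uniformly random $P\in K^m$ satisfies
\[ \Pr[\,P\in J^m\text{ and $P$ is predictive}\,]\ \ge\ \theta^m .\]
\end{claim}

\begin{proof}
We will use a standard fact twice.
\begin{quote}
$(*)$ Every infinite sequence of events of probability at least $\kappa>0$ has
an infinite subsequence in which all pairwise intersections have probability
at least $\kappa^2/2$.
\end{quote}
Indeed, otherwise Ramsey's theorem gives an infinite subsequence in which all
pairwise intersections have smaller probability. Let $X$ count how many of its
first $N$ events occur. Then $(N\kappa)^2\le\E X^2\le N+N^2\kappa^2/2$, which
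is false for $N>2/\kappa^2$.

Write $m_j=2^j$ for $j\ge2$, and suppose that the claim fails. Then for every
$R$ there are $K$, a cost function, and sets $J_2,\dots,J_R$ of size at least
$c|K|$, such that $J_j$ violates the inequality for $m=m_j$. Put $J_j=K$ for
$j>R$. Draw $a_1,a_2,\dots$ independently and uniformly from $K$, and define
the bits
\[ Y_{l,j}=\mathbf 1[a_l\in J_j],\qquad
   Z_j=\mathbf 1\Big[\sum_{m_j/2<l\le m_j} d(a_l\mid a_1,\dots,a_{l-1})
   \ge\gamma/4\Big]. \]
Let $\mathcal C_j(m)$ be the event that $Y_{l,j}=1$ for all $l\le m$. These
bits have three properties.
\begin{itemize}
\item[(a)] The rows $(Y_{l,j})_{j\ge2}$, for $l=1,2,\dots$, are independent and
identically distributed, and $\Pr[Y_{l,j}=1]\ge c$. For every $m$, the rows
with $l>m$ are independent of the collection consisting of the rows with
$l\le m$ and the bits $Z_j$ with $m_j\le m$.
\item[(b)] With probability one, $\sum_j Z_j\le 4/\gamma$.
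\item[(c)] $\Pr[\mathcal C_j(m_j)\text{ and }Z_j=0]\le2\theta^{m_j}$ for
$2\le j\le R$.
\end{itemize}
Property (a) is clear. Property (b) follows from~\eqref{eq:chain}, as the
ranges $(m_j/2,m_j]$ are disjoint. For (c), write $m=m_j$ and
$Q_l=(a_1,\dots,a_{l-1})$. By the choice of $J_j$, the probability that
$\mathcal C_j(m)$ holds and $(a_1,\dots,a_m)$ is predictive is less than
$\theta^m$. If $Z_j=0$, then $a_l\in L_m(Q_l)$ for at least $m/4$ indices
$l\le m$. If moreover $(a_1,\dots,a_m)$ is not predictive, then for each of
these indices we have
\[ a_l\in L_m(Q_l)\quad\text{and}\quad |L_m(Q_l)|<\eta|K| . \]
Given $Q_l$, this event has probability at most $\eta$. So it occurs for $m/4$
indices with probability at most $2^m\eta^{m/4}=\theta^m$, which proves (c).

Now let $R\to\infty$. There are countably many bits, so along a subsequence
the probability of every event that depends on finitely many of them
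converges. The limits define a joint distribution of the bits. Each of
(a)--(c) is a family of equations and weak inequalities among such
probabilities. Hence the limit distribution satisfies (a), (b), and (c) for
\emph{all} $j\ge2$. We show that no such distribution exists.

By $(*)$ there is an infinite set $X_0$ of indices such that
$\Pr[Y_{l,j}=Y_{l,j'}=1]\ge\beta$ for all $j,j'\in X_0$. We prove by induction
on $i$ that there are an integer $m\ge0$, a number $\kappa>0$, an infinite set
$X\subseteq X_0$, and an event $\mathcal G$, such that:
\begin{itemize}
\item $\mathcal G$ is determined by the bits $Z_j$ with $m_j\le m$, and implies
that at least $i$ of them equal $1$;
\item $\Pr[\mathcal G\cap\mathcal C_j(m)]\ge\kappa$ for every $j\in X$.
\end{itemize}
For $i=0$ take $m=0$, $\kappa=1$, $X=X_0$, and the sure event. For the
inductive step, use $(*)$ to replace $X$ by an infinite subset in which
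$\Pr[\mathcal G\cap\mathcal C_j(m)\cap\mathcal C_{j'}(m)]\ge\kappa^2/2$ for
all $j,j'$. Since $\theta=\beta/2$, we can fix $j\in X$ so large that $m_j>m$
and $2\theta^{m_j}\le(\kappa^2/4)\beta^{m_j}$. By (a), every $j'\in X$
satisfies
\[ \Pr[\mathcal G\cap\mathcal C_j(m_j)\cap\mathcal C_{j'}(m_j)]
   \ \ge\ (\kappa^2/2)\beta^{m_j-m}\ \ge\ (\kappa^2/2)\beta^{m_j}. \]
Subtracting the bound in (c) gives
\[ \Pr[\mathcal G\cap\{Z_j=1\}\cap\mathcal C_{j'}(m_j)]
   \ \ge\ (\kappa^2/4)\beta^{m_j}. \]
This is the statement for $i+1$, with $m_j$ in place of $m$ and
$\mathcal G\cap\{Z_j=1\}$ in place of $\mathcal G$. For $i>4/\gamma$ the
statement contradicts (b).
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:net}]
Take $m$ from Claim~\ref{clm:scale}. For each predictive $P\in K^m$, fix a
prefix $Q_P$ of length less than $m$ with $|L_m(Q_P)|\ge\eta|K|$. Let $A$
consist of $Cm$ independent uniform elements of $K$, and say that $P$ is
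\emph{missed} if $A\cap L_m(Q_P)=\emptyset$. Each predictive $P$ is missed with
probability at most $e^{-\eta Cm}<\theta^m$. So we can fix $A$ such that the
missed sequences form less than a $\theta^m$ fraction of $K^m$. By the claim,
for every $J$ with $|J|\ge c|K|$, some predictive $P\in J^m$ is not missed.
Take $Q=Q_P$ and any $a\in A\cap L_m(Q)$.
\end{proof}

\subsection{From a scale to a coloring}

\begin{proof}[Proof of Theorem~\ref{thm:glue}]
Let $C=C(c)$, $\gamma=\eps/(2C)$, $M=M(c,\gamma)$ and $t=CM$. We regard parts
of different partitions as different objects, even if they are equal as sets.
Let $K_u$ be the set of the $s$ parts that contain the vertex $u$. For a
sequence $Q$ of parts, let $V(Q)$ be their intersection, which is the whole
vertex set if $Q$ is empty. On $K_u$, define
\[ d(a\mid Q)=\log_n\frac{|V(Q)|}{|V(Q)\cap a|}. \]
All these sets contain $u$, and the sum in~\eqref{eq:chain} telescopes to at
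most $\log_n n=1$. So $d$ is a cost function. Every neighbor $v$ of $u$ has
$|K_u\cap K_v|\ge cs$. Hence Lemma~\ref{lem:net} gives $m_u\le M$ and
$A_u\subseteq K_u$ with $|A_u|\le Cm_u$, such that:
\begin{quote}
$(\dagger)$ For every neighbor $v$ of $u$, there are $a\in A_u$ and a sequence
$Q$ of fewer than $m_u$ parts in $K_u\cap K_v$ with
$|V(Q)\cap a|\ge n^{-\gamma/m_u}|V(Q)|$.
\end{quote}
Since $C$ and $M$ are constants, exhaustive search finds such $m_u$ and $A_u$
in polynomial time.

We use a separate palette for each value of $m_u$. So fix $m$, and consider
only vertices with $m_u=m$ from now on. (The parts, and the sets $V(Q)$, stay
as they were.) Let $B_u$ consist of $K_u$ together with all parts $a$, in any
of the partitions, such that $|V(Q)\cap a|\ge n^{-\gamma/m}|V(Q)|$ for some
sequence $Q$ of fewer than $m$ parts in $K_u$. For a given $Q$, each partition
has at most $n^{\gamma/m}$ such parts. Therefore
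\[ |B_u|\le\Lambda:=\lceil (s+1)^{m+1}n^{\gamma/m}\rceil . \]
Consider the following random experiment.

\begin{center}\fbox{\begin{minipage}{14cm}
\textbf{Glue-Sample}
\begin{itemize}
\item Independently, make each part \emph{active} with probability
$1/(2\Lambda)$. Label each active part with a uniformly random color in
$\{1,\dots,\chi\}$.
\item Output every vertex $u$ for which both conditions hold:
\begin{itemize}
\item the active parts in $B_u$ are exactly those in $A_u$;
\item for each $a\in A_u$, the color of $u$ in the given coloring of $a$ equals
the label of $a$.
\end{itemize}
\end{itemize}
\end{minipage}}\end{center}

The output is an independent set. Suppose that adjacent vertices $u$ and $v$
are both output. By $(\dagger)$, some $a\in A_u$ belongs to $B_v$. This part is
active because $u$ is output. Since $v$ is output, it follows that $a\in A_v$.
So $u$ and $v$ both lie in $a$ and have the same color there, a contradiction.

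Since $A_u\subseteq B_u$ and $(1-\frac1{2\Lambda})^{\Lambda}\ge\frac12$, each
vertex is output with probability at least
\[ \tfrac12(2\Lambda\chi)^{-Cm}\ \ge\
   \xi:=\tfrac12\big(4(s+1)^{M+1}\big)^{-t}\,n^{-\eps/2}\,\chi^{-t}. \]
Here we used $(n^{\gamma/m})^{Cm}=n^{\eps/2}$. The event that $u$ is output
prescribes the state of each part in $B_u$, so its conditional probabilities
are easy to compute. By the method of conditional expectations, we find an
independent set that contains a $\xi$ fraction of the uncolored vertices, and
we give them a new color. After at most $1+\xi^{-1}\ln n$ such steps, none are
left. Over all $m$ we use at most $M(1+\xi^{-1}\ln n)$ colors. As
$s\le\log^2n$, this is at most $n^{\eps}\chi^t$ for large $n$.
\end{proof}

\section{An SDP based algorithm for arbitrary graphs}\label{sec:alg}

We first recall the Lasserre relaxation~\cite{Las}. There is a variable $x_u$
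for each vertex, and polynomials are reduced by $x_u^2=x_u$. A \emph{level-$L$
solution} is a linear functional $\pE$ on polynomials of degree at most $2L$
such that
\begin{align}
\pE\,1&=1,\label{sdp:one}\\
\pE\,z^2&\ge0 &&\text{for every polynomial $z$ of degree at most $L$,}
\label{sdp:psd}\\
\pE\prod_{u\in S}x_u&=0 &&\text{whenever $|S|\le 2L$ and $S$ contains an edge.}
\label{sdp:edge}
\end{align}
Evaluation at the indicator of an independent set is a solution. We call
$\pE x_u$ the \emph{value} of $u$. For $L\ge1$, applying~\eqref{sdp:psd} to
$x_u$, $1-x_u$ and $1-x_u-x_v$ shows that values lie in $[0,1]$, and that the
values of adjacent vertices sum to at most $1$.

Let $T\subseteq V$ with $|T|<L$. For $\sigma\in\{0,1\}^T$, let $I_\sigma$ be
the polynomial of degree $|T|$ that indicates the assignment $\sigma$. Since
$I_\sigma^2=I_\sigma$, the numbers $\pE I_\sigma$ form a probability
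distribution. If $\pE I_\sigma>0$, then the \emph{conditioned} functional
$\pE_\sigma z=\pE[I_\sigma z]/\pE I_\sigma$ is a solution of level $L-|T|$.

Give the polynomials of degree at most one the inner product
$\ip{y}{z}=\pE[yz]$, identifying those at distance zero. The \emph{vector} of
$u$ is $f_u=x_u-\pE x_u$. Then $|f_u|\le1$, and
\begin{equation}\label{eq:edge}
\ip{f_u}{f_v}=-\pE x_u\cdot\pE x_v\qquad\text{for every edge }uv .
\end{equation}
Let $\Pi_T$ be the orthogonal projection on the span of $\{f_v:v\in T\}$.
Throughout this section we fix constants $p\in(0,1/2]$ and $\delta\in(0,1)$,
and set
\[ \rho=p^2/2,\qquad h=\lceil n^{\delta}\rceil,\qquad r=\lceil 2/\rho^2\rceil .\]

\begin{definition}
A set $U\subseteq V$ is \emph{flat} if there is $T\subseteq V$ with $|T|\le h$
such that $|\Pi_Tf_u|\ge\rho$ for all $u\in U$. Finding a flat set includes
finding such a $T$.
\end{definition}

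\paragraph{Algorithm outline.}
We alternate between two steps. A \emph{covering step} constructs a $c$-cover
by flat sets. A \emph{conditioning step} splits a flat set into a few pieces,
and raises all values in each piece by $\rho^2/4$. After $r$ rounds the pieces
are independent, and we return up the recursion using Theorem~\ref{thm:glue}.

\subsection{The Algorithm}

We begin with the conditioning step.

\begin{lemma}\label{lem:raise}
Let $U$ be flat for a solution $\pE$ of level greater than $h$. We can
partition $U$ into $O(\log n)$ sets $U_\sigma$, indexed by assignments
$\sigma\in\{0,1\}^T$ of positive probability, such that
$\pE_\sigma x_u\ge\pE x_u+\rho^2/4$ for every $u\in U_\sigma$.
\end{lemma}

\begin{proof}
Fix $u\in U$. Draw $\sigma$ with probability $\pE I_\sigma$, and let
$\Delta=\pE_\sigma x_u-\pE x_u$. The projection $z=\Pi_Tf_u$ is represented by
a polynomial in the variables of $T$, so $I_\sigma z=z(\sigma)I_\sigma$.
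Assignments with $\pE I_\sigma=0$ have $\pE[I_\sigma f_u]=0$ by
Cauchy--Schwarz. Hence
\[ |z|^2=\pE[f_uz]=\E_\sigma[\Delta\cdot z(\sigma)]
   \le(\E\Delta^2)^{1/2}\,|z| , \]
and so $\E\Delta^2\ge\rho^2$. As $\E\Delta=0$ and $|\Delta|\le1$, we get
$\E\max\{\Delta,0\}=\E|\Delta|/2\ge\rho^2/2$. It follows that
$\Pr[\Delta\ge\rho^2/4]\ge\rho^2/4$. Thus for any subset of $U$, some $\sigma$
raises the values of a $\rho^2/4$ fraction of its vertices by $\rho^2/4$.
Choosing such assignments greedily exhausts $U$ in $O(\log n)$ steps.
\end{proof}

The covering step rests on the next lemma. It says that if vectors are
correlated along edges but not globally, then some small set keeps a constant
fraction of its edges.

\begin{lemma}\label{lem:small}
There is $c_1=c_1(\rho,\delta)\in(0,1)$ with the following property. Let $F$
be a nonempty set of edges with weights in $[1,n]$. Let $g_u$ be vectors of
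length at most $1$ such that
\[ \ip{g_u}{g_v}\le-\rho\ \text{ for all }uv\in F,\qquad
   \E_{u,v\sim\pi_F}\ip{g_u}{g_v}^2\le16n^{-\delta}, \]
where $u$ and $v$ are independent in the expectation. Then in polynomial time
we can find a nonempty set $S$ of endpoints of edges of $F$, with
$\pi_F(S)\le n^{-\delta/4}$, such that the edges of $F$ inside $S$ have at
least $c_1$ times the weight of the edges of $F$ that meet $S$.
\end{lemma}

\begin{proof}
Write $\pi=\pi_F$, and discard vertices outside its support. Then
$\pi(u)\ge n^{-3}$ for all $u$. Let $P$ be the random walk operator of $F$.
It is a self-adjoint contraction on $L^2(\pi)$; we use $\|\cdot\|$ for the norm
of this space. Let $\varphi_i$ be an orthonormal eigenbasis, with eigenvalues
$\lambda_i$, and put $\kappa_i=|\E_{u\sim\pi}\varphi_i(u)g_u|^2$. Expanding
$u\mapsto g_u$ in this basis gives
\[ \sum_i\kappa_i=\E_\pi|g_u|^2\le1,\qquad
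   \sum_i\kappa_i\lambda_i=\E_{(u,v)\in F}\ip{g_u}{g_v}\le-\rho . \]
Also, $\kappa_i$ is the coefficient of $\varphi_i(u)\varphi_i(v)$ in the
function $(u,v)\mapsto\ip{g_u}{g_v}$. So $\sum_i\kappa_i^2\le16n^{-\delta}$ by
Bessel's inequality. Let $\ell=\lfloor\delta\ln n/(8\ln(1/\rho))\rfloor$, so
that $\rho^{4\ell}\ge n^{-\delta/2}$. By the H\"older and Cauchy--Schwarz
inequalities,
\[ \rho^{2\ell}\le\sum_i\kappa_i\lambda_i^{2\ell}
   \le\Big(16n^{-\delta}\sum_i\lambda_i^{4\ell}\Big)^{1/2}. \]
Let $e_u=\mathbf 1_u/\pi(u)$, which has mean $1$ and satisfies
$\|e_u\|^2\le n^3$. We have shown that
\[ \E_{u\sim\pi}\|P^{2\ell}e_u\|^2=\sum_i\lambda_i^{4\ell}\ge n^{\delta/2}/16 .\]
Fix $u$ with $\|P^{2\ell}e_u\|^2\ge n^{\delta/2}/16\ge1$, and put
$\lambda=\rho^{24/\delta}/2$. For some $0\le j<2\ell$, the nonnegative
function $\phi=P^je_u$ satisfies
\[ \|P\phi\|^2\ge n^{-3/(2\ell)}\|\phi\|^2\ge2\lambda\|\phi\|^2 , \]
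where we used $\ell\ge\delta\ln n/(16\ln(1/\rho))$. Let $\psi=\phi+P\phi$. Then
$\psi$ has mean $2$, and $\|\psi\|^2\ge\|\phi\|^2\ge n^{\delta/2}/16$. Dropping
two nonnegative terms, and using $\|\psi\|\le2\|\phi\|$, we obtain
\[ \ip{\psi}{P\psi}\ge2\|P\phi\|^2\ge\lambda\|\psi\|^2 . \]

Let $\tau=\lambda\|\psi\|^2/8$ and $\psi'=\psi\cdot\mathbf 1[\psi>\tau]$. The
support of $\psi'$ has measure at most $2/\tau\le n^{-\delta/4}$. For a random
edge $(v,v')$, let $y$ and $Y$ be the smaller and the larger of $\psi'(v)$ and
$\psi'(v')$. Since $yY\ge\psi(v)\psi(v')-\tau(\psi(v)+\psi(v'))$, we have
$\E\,yY\ge\lambda\|\psi\|^2/2$. Also $\E Y^2\le2\|\psi\|^2$. By
Cauchy--Schwarz,
\[ \frac{\E y^2}{\E Y^2}\ge\Big(\frac{\E\,yY}{\E Y^2}\Big)^2\ge\frac{\lambda^2}{16}. \]
Let $S_b=\{v:\psi'(v)^2>b\}$. Then $\E y^2$ is the integral over $b>0$ of the
probability that a random edge lies inside $S_b$, and $\E Y^2$ is the integral
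of the probability that it meets $S_b$. So some nonempty $S_b$ has the required
properties, with $c_1=\lambda^2/16$. We find it by trying all $u$, all $j$, and
all level sets of $\psi$.
\end{proof}

\begin{lemma}\label{lem:partition}
There is $c_0=c_0(\rho,\delta)\in(0,1)$ with the following property. Let $H$
be a nonempty set of edges of $G$ with weights in $[1,n]$, all of whose
endpoints have value at least $p$. Then in polynomial time we can find disjoint
flat sets such that the edges of $H$ lying inside these sets have total weight
at least $c_0w(H)$.
\end{lemma}

\begin{proof}
We first show how to find one of the following, using only endpoints of edges
of $H$:
\begin{itemize}
\item[(i)] a flat set that contains at least half of the weight of $H$; or
\item[(ii)] vertex-disjoint nonempty edge sets $H_1,H_2,\ldots\subseteq H$,
each of weight at most $n^{-\delta/4}w(H)$, with total weight at least
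$(c_1/4)w(H)$.
\end{itemize}
Start with $T=\emptyset$, and maintain $g_u=f_u-\Pi_Tf_u$. As long as some
vertex $v$ satisfies $\E_{u\sim\pi_H}\ip{g_u}{g_v}^2>1/h$, add $v$ to $T$. This
lowers $\E_{\pi_H}|g_u|^2$ by $\E_{u\sim\pi_H}\ip{g_u}{g_v}^2/|g_v|^2>1/h$. So
we stop with $|T|\le h$ and $\E_{u,v\sim\pi_H}\ip{g_u}{g_v}^2\le n^{-\delta}$.

By~\eqref{eq:edge}, every edge of $H$ has $\ip{f_u}{f_v}\le-2\rho$. Hence it
satisfies $\ip{\Pi_Tf_u}{\Pi_Tf_v}\le-\rho$ or $\ip{g_u}{g_v}\le-\rho$. In the
first case both projections have length at least $\rho$. If such edges have
half of the weight, their endpoints give (i).

Otherwise, let $F$ be the set of the other edges, so $w(F)>w(H)/2$. As long as
$w(F)\ge w(H)/4$, we have $\pi_F\le4\pi_H$ pointwise, and
Lemma~\ref{lem:small} applies to $F$. Take the set $S$ that it provides, record
the edges of $F$ inside $S$ as the next $H_i$, and delete from $F$ all edges
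that meet $S$. Then $w(H_i)\le\pi_F(S)w(F)\le n^{-\delta/4}w(H)$, with $F$ as
it was before the deletion. In total we delete weight at least $w(H)/4$, and
we record at least a $c_1$ fraction of it. This gives (ii).

In case (i) we output the flat set, and in case (ii) we recurse on each $H_i$,
starting again from $T=\emptyset$. All the edge sets have weight between $1$
and $n^3$. So case (ii) occurs at most $12/\delta$ times along any branch, and
we may take $c_0=\frac12(c_1/4)^{12/\delta}$.
\end{proof}

Reweighting now turns this average guarantee into one for every edge.

\begin{lemma}\label{lem:cover}
Let $c=c_0/6$. If all vertices of $W$ have value at least $p$, then in
polynomial time we can find a $c$-cover of $G[W]$ by $O(\log n)$ partitions, in
which every part is flat or a singleton.
\end{lemma}

\begin{proof}
If $G[W]$ has no edges, use the partition into singletons. Otherwise, give
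every edge the weight $2^{\lfloor\log_2n\rfloor}$. In each round, apply
Lemma~\ref{lem:partition} to the remaining edges, and complete the flat sets to
a partition of $W$ by adding singletons. Halve the weight of every edge that
lies inside a part, and remove it if its weight drops below $1$. The total
weight starts below $n^3$, and each round multiplies it by at most $1-c_0/2$.
So no edges remain after $s\le1+(6/c_0)\ln n$ rounds. Each edge was inside a
part in more than $\log_2n$ rounds, and $\log_2n\ge1+\ln n\ge cs$.
\end{proof}

We can now state the algorithm. It takes a set $W$, a solution $\pE$, and the
current depth $i$.

\begin{center}\fbox{\begin{minipage}{14cm}
\textbf{Color$(W,\pE,i)$}
\begin{itemize}
\item If $i=r$, give all of $W$ one color and return.
\item \textbf{Covering step.} Find a $c$-cover of $G[W]$ by
Lemma~\ref{lem:cover}.
\item \textbf{Conditioning step.} For each part $U$ with $|U|>1$:
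\begin{itemize}
\item Split $U$ into sets $U_\sigma$ by Lemma~\ref{lem:raise}.
\item Color $U$ by running Color$(U_\sigma,\pE_\sigma,i+1)$ for each of these
sets, with disjoint palettes.
\end{itemize}
\item Combine the colorings of the parts into a coloring of $G[W]$ by
Theorem~\ref{thm:glue}, with parameters $c$ and $\eps_i/2$.
\end{itemize}
\end{minipage}}\end{center}

The constants $\eps_i$ are determined by the target exponent $\eps\in(0,1)$:
\[ \eps_0=\eps,\qquad t_i=t(c,\eps_i/2),\qquad \eps_{i+1}=\frac{\eps_i}{4t_i}. \]
Note that neither $c$ nor the depth $r$ depends on $\eps$.

\subsection{Performance guarantee}

\begin{theorem}\label{thm:round}
Let $\pE$ be a solution of level $1+rh$, and let $W$ be the set of vertices of
value at least $p$. Then \emph{Color}$(W,\pE,0)$ colors $G[W]$ with at most
$n^{\eps}$ colors, using $n^{O(h)}$ arithmetic operations.
\end{theorem}

\begin{proof}
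By Lemma~\ref{lem:raise}, in every call at depth $i$ the solution has level at
least $1+(r-i)h$, and all vertices of the current set have value at least
$p+i\rho^2/4$. In particular, Lemmas~\ref{lem:raise} and~\ref{lem:cover} apply
whenever $i<r$.

We show by downward induction that a call at depth $i$ returns a coloring with
at most $n^{\eps_i}$ colors. At depth $r$ all values exceed $1/2$, so the set
is independent. At depth $i<r$, the inductive hypothesis shows that each part
is colored with $\chi=O(\log n)\cdot n^{\eps_{i+1}}\le n^{2\eps_{i+1}}$
colors. By Theorem~\ref{thm:glue}, the call uses at most
\[ n^{\eps_i/2}\chi^{t_i}\le n^{\eps_i/2}\cdot n^{2t_i\eps_{i+1}}=n^{\eps_i} \]
colors. Only finitely many constants are involved, so all the bounds that
require large $n$ hold simultaneously.

Each call makes $O(n\log^2n)$ recursive calls, and the depth is constant. So
there are polynomially many calls, and each of them performs $n^{O(h)}$
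operations.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $p=\alpha/4$ and $\delta=\eps/2$. The relaxation of level $1+rh$ has a
solution with $\sum_u\pE x_u\ge\alpha n$. In time $n^{O(h)}$ we find one with
$\sum_u\pE x_u\ge\alpha n/2$; see Appendix~\ref{app:sdp}. At least $\alpha n/4$
vertices have value at least $p$. Theorem~\ref{thm:round} colors them with at
most $n^{\eps}$ colors, and we output the largest color class. It has at least
$(\alpha/4)n^{1-\eps}$ vertices. The total time is
$n^{O(h)}=2^{O(n^{\eps})}$.
\end{proof}

\section{Coloring, low log-densities and bicliques}\label{sec:ext}

\subsection{Coloring}

\begin{proof}[Proof of Theorem~\ref{thm:color}]
Any $n'$ vertices of a $q$-colorable graph contain an independent set of size
$n'/q$. Apply Theorem~\ref{thm:main} repeatedly to the uncolored vertices, with
$\alpha=1/q$, and give each set found a new color. Reducing the number of
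uncolored vertices from $n'$ to $n'/2$ takes $O((n')^{\eps})$ colors. These
bounds sum to $O(n^{\eps})$.
\end{proof}

\subsection{Subgraphs of low log-density}

Random pruning of edges, used for DkS in~\cite[Appendix~A.2]{BCCFV}, extends
Theorem~\ref{thm:main} from independent sets to subgraphs of any density.

\begin{corollary}\label{cor:logdensity}
For all constants $\alpha,\eps\in(0,1)$ there is a randomized algorithm that
runs in time $2^{O(n^{\eps})}$ and has the following guarantee. Given $d\ge1$
and a graph with an induced subgraph on at least $\alpha n$ vertices of average
degree at most $d$, it finds with probability at least $2/3$ an induced
subgraph on $\Omega(n^{1-\eps})$ vertices of average degree at most $d$.
\end{corollary}

\begin{proof}
Form $G'$ by keeping each edge independently with probability $1/d$. With
probability at least $3/4$, the promised subgraph has average degree at most
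$4$ in $G'$. By Tur\'an's theorem, $G'$ then has an independent set of size
$\alpha n/5$. So we can find a set $I$ of size $\Omega(n^{1-\eps/2})$ that is
independent in $G'$.

A set of $j$ vertices that spans more than $3dj\ln n$ edges of $G$ is
independent in $G'$ with probability at most $n^{-3j}$. By a union bound, with
probability $1-o(1)$ no such set is independent in $G'$, and then $G[I]$ has
average degree at most $6d\ln n$. Deleting a vertex of maximum degree does not
increase the fraction of pairs that are edges. We do this until
$\lfloor|I|/(6\ln n)\rfloor$ vertices remain, at which point the average degree
is at most $d$.
\end{proof}

\subsection{Balanced bicliques}

\begin{corollary}
For all constants $\alpha,\eps\in(0,1)$, if $G$ contains a complete bipartite
subgraph with at least $\alpha n$ vertices on each side, then in time
$2^{O(n^{\eps})}$ we can find one with $\Omega(n^{1-\eps})$ vertices on each
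side.
\end{corollary}

\begin{proof}
Form a graph whose vertices are the ordered pairs $(u,v)$ with $uv\in E$. Join
distinct pairs $(u,v)$ and $(u',v')$ if $uv'\in E$ and $u'v\in E$. This graph
has at most $n^2$ vertices and a clique of size $\alpha^2n^2$. By
Theorem~\ref{thm:main}, with exponent $\eps/2$, we find a clique of
$\Omega(n^{2-\eps})$ pairs. Let $A$ and $B$ be the sets of its first and second
coordinates. Every vertex of $A$ is adjacent to every vertex of $B$, so in
particular these sets are disjoint. Since $|A||B|=\Omega(n^{2-\eps})$ and
$|A|,|B|\le n$, both have size $\Omega(n^{1-\eps})$.
\end{proof}

\subsection{Limits on hardness of approximation}

\begin{proof}[Proof of Corollary~\ref{cor:nohard}]
For any $0<\delta<\min\{\eps,1\}$, run the algorithm of
Theorem~\ref{thm:color} or Theorem~\ref{thm:main} with exponent $\delta$, for
its stated time bound. Check whether it outputs a coloring with fewer than
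$n^{\eps}$ colors, or respectively an independent set with more than
$n^{1-\eps}$ vertices. For large $n$ this solves the gap problem in time
$2^{O(n^{\delta})}$. As $\delta$ is arbitrarily small, a polynomial time
reduction from SAT would give $\mathrm{NP}\subseteq\mathrm{SUBEXP}$.
\end{proof}

\begin{corollary}
Suppose that a language has a PCP verifier that uses $O(\log n)$ random bits on
inputs of length $n$, has $O(1)$ accepting views for each random string
(listable in polynomial time), and has completeness $\Omega(1)$ and soundness
error $n^{-\Omega(1)}$. Then the language is in $\mathrm{SUBEXP}$.
\end{corollary}

\begin{proof}
By padding, assume that the number $R$ of random strings satisfies
$n\le R\le n^{O(1)}$. Following~\cite{FGLSS}, take a vertex for each random
string and each of its accepting views, and join views that are consistent.
This graph has $O(R)$ vertices, and its clique number is $R$ times the maximum
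acceptance probability. The clique number is therefore $\Omega(R)$ for inputs
in the language, and $R^{1-\Omega(1)}$ for the others. Theorem~\ref{thm:main}
separates these cases for every sufficiently small exponent.
\end{proof}

\begin{thebibliography}{BCCFV10}\small

\bibitem[ABS15]{ABS} S.~Arora, B.~Barak and D.~Steurer. Subexponential
algorithms for unique games and related problems. \emph{J.\ ACM} 62, 2015.

\bibitem[ACC06]{ACC} S.~Arora, E.~Chlamtac and M.~Charikar. New approximation
guarantee for chromatic number. \emph{STOC}, 2006.

\bibitem[AG11]{AG} S.~Arora and R.~Ge. New tools for graph coloring.
\emph{APPROX}, 2011.

\bibitem[AK98]{AK} N.~Alon and N.~Kahale. Approximating the independence number
via the $\vartheta$-function. \emph{Math.\ Programming} 80, 1998.

\bibitem[BCCFV10]{BCCFV} A.~Bhaskara, M.~Charikar, E.~Chlamtac, U.~Feige and
A.~Vijayaraghavan. Detecting high log-densities -- an $O(n^{1/4})$
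approximation for densest $k$-subgraph. \emph{STOC}, 2010. arXiv:1001.2891.

\bibitem[BHK25]{BHK} M.~Bafna, J.-T.~Hsieh and P.~K.~Kothari. Rounding large
independent sets on expanders. \emph{STOC}, 2025.

\bibitem[Blu94]{Blum} A.~Blum. New approximation algorithms for graph coloring.
\emph{J.\ ACM} 41, 1994.

\bibitem[BRS11]{BRS} B.~Barak, P.~Raghavendra and D.~Steurer. Rounding
semidefinite programming hierarchies via global correlation. \emph{FOCS}, 2011.

\bibitem[Chl07]{Chl} E.~Chlamtac. Approximation algorithms using hierarchies of
semidefinite programming relaxations. \emph{FOCS}, 2007.

\bibitem[DMR09]{DMR} I.~Dinur, E.~Mossel and O.~Regev. Conditional hardness for
approximate coloring. \emph{SIAM J.\ Comput.} 39, 2009.

\bibitem[FGLSS96]{FGLSS} U.~Feige, S.~Goldwasser, L.~Lov\'asz, S.~Safra and
M.~Szegedy. Interactive proofs and the hardness of approximating cliques.
\emph{J.\ ACM} 43, 1996.

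\bibitem[FLS04]{FLS} U.~Feige, M.~Langberg and G.~Schechtman. Graphs with tiny
vector chromatic numbers and huge chromatic numbers. \emph{SIAM J.\ Comput.}
33, 2004.

\bibitem[FMW26]{FMW} Y.~Fei, D.~Minzer and S.~Wang. On the hardness of
$4$-to-$1$ games with perfect completeness. arXiv:2610.12378, 2026.

\bibitem[F\"ur83]{Fur} Z.~F\"uredi. On finite set-systems whose every
intersection is a kernel of a star. \emph{Discrete Math.} 47, 1983.

\bibitem[GJ24]{GJ} V.~Guruswami and R.~Jain. Exponential time approximation for
coloring $3$-colorable graphs. Preprint, 2024.

\bibitem[GLS88]{GLS} M.~Gr\"otschel, L.~Lov\'asz and A.~Schrijver.
\emph{Geometric Algorithms and Combinatorial Optimization}. Springer, 1988.

\bibitem[GS11]{GSi} V.~Guruswami and A.~K.~Sinop. Lasserre hierarchy, higher
eigenvalues, and approximation schemes for graph partitioning and quadratic
integer programming with PSD objectives. \emph{FOCS}, 2011.

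\bibitem[GS20]{GSa} V.~Guruswami and S.~Sandeep. $d$-to-$1$ hardness of coloring
$3$-colorable graphs with $O(1)$ colors. \emph{ICALP}, 2020.

\bibitem[HW87]{HW} D.~Haussler and E.~Welzl. $\eps$-nets and simplex range
queries. \emph{Discrete Comput.\ Geom.} 2, 1987.

\bibitem[JPRX23]{JPRX} C.~Jones, A.~Potechin, G.~Rajendran and J.~Xu.
Sum-of-squares lower bounds for densest $k$-subgraph. \emph{STOC}, 2023.
arXiv:2303.17506.

\bibitem[KMS98]{KMS} D.~Karger, R.~Motwani and M.~Sudan. Approximate graph
coloring by semidefinite programming. \emph{J.\ ACM} 45, 1998.

\bibitem[KTY24]{KTY} K.~Kawarabayashi, M.~Thorup and H.~Yoneda. Better coloring
of $3$-colorable graphs. \emph{STOC}, 2024.

\bibitem[Las01]{Las} J.~B.~Lasserre. An explicit exact SDP relaxation for
nonlinear $0$-$1$ programs. \emph{IPCO}, 2001.

\bibitem[Man26]{Man} P.~Manurangsi. Almost-polynomial ratio Almost-ETH-hardness
of approximating densest $k$-subgraph. arXiv:1611.05991, revised 2026.

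\bibitem[Ste10]{Ste} D.~Steurer. Subexponential algorithms for $d$-to-$1$
two-prover games and for certifying almost perfect expansion. Manuscript, 2010.

\bibitem[Wig83]{Wig} A.~Wigderson. Improving the performance guarantee for
approximate graph coloring. \emph{J.\ ACM} 30, 1983.

\bibitem[Zuc07]{Zuc} D.~Zuckerman. Linear degree extractors and the
inapproximability of max clique and chromatic number. \emph{Theory of
Computing} 3, 2007.

\end{thebibliography}

\appendix

\section{Solving the SDP}\label{app:sdp}

Our analysis uses an exactly feasible solution of level $L=1+rh$. We explain
how to compute a nearly optimal one in time $n^{O(L)}$.

Take a variable $y_S=\pE\prod_{u\in S}x_u$ for each nonempty independent set
$S$ of size at most $2L$. Set $y_\emptyset=1$, and $y_S=0$ for the sets that
contain an edge. Let $N$ be the number of independent sets of size at most
$L$. Constraint~\eqref{sdp:psd} says that the $N\times N$ matrix
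$(y_{S\cup S'})$ indexed by these sets is positive semidefinite. For $|S|\le L$
the monomial of $S$ is idempotent, so $0\le y_S\le1$. By Cauchy--Schwarz, all
the variables lie in $[-1,1]$.

The uniform distribution on these $N$ independent sets gives a feasible point.
Its matrix is $ZZ^{\top}/N$, where $Z$ is the inclusion matrix of the sets.
Ordered by size, $Z$ is triangular with unit diagonal. So $ZZ^{\top}$ has
determinant $1$ and eigenvalues at most $N^2$, and the least eigenvalue of
$ZZ^{\top}/N$ is at least $N^{-2N}$. Hence the feasible region contains a ball
of radius $N^{-2N-1}$ around a known point.

The ellipsoid method~\cite{GLS} finds, in time $n^{O(L)}$, a rational point
that is optimal and feasible up to an error much smaller than this radius.
Moving it a small fraction of the way toward the center of the ball makes it
exactly feasible, while keeping at least half of the optimal objective value.
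The rounding algorithm needs the vectors $f_u$, $\Pi_Tf_u$ and $g_u$ only
through their inner products, which are rational and can be computed by
Gaussian elimination. Since the recursion has constant depth, all numbers have
$n^{O(L)}$ bits.

\end{document}
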